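\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sad}{\mathcal{S}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hW}{\widehat{W}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Aperiodic Reeb flows and hypertight connected sums]{A counterexample
to the sutured Weinstein conjecture, and hypertight connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}


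\begin{abstract}
We show that the sutured version of the Weinstein conjecture fails in every
odd dimension $\geq 7$. As a consequence, Hofer's theorem on contractible
Reeb orbits in reducible $3$-manifolds does not extend to higher dimensions:
there are closed hypertight contact manifolds that are non-trivial smooth
connected sums, have a free product as fundamental group, and contain
non-separating spheres.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}
The Weinstein conjecture predicts a periodic Reeb orbit for each contact
form on a closed manifold. A contact form is called \emph{hypertight} if none
of its periodic Reeb orbits is contractible. Hofer~\cite{hofe93} showed that
a closed $3$-manifold with a hypertight contact form has trivial second
homotopy group. Such a manifold is therefore prime, it contains no
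non-separating sphere, and its fundamental group is not a free product.

Geiges and Zehmisch carried the first two conclusions over to higher
dimensions. Their result concerns \emph{standard} spheres, that is,
embedded $2n$-spheres with the same germ of contact structure as the belt
sphere of a contact connected sum. See also~\cite{gnw16}.

\begin{thm}[Geiges--Zehmisch~\cite{geze16a}]
\label{thm:GZ}
Let $M$ be a closed, connected manifold of dimension $2n+1\geq 5$ with a
hypertight contact form. Then every standard sphere in $M$ separates.
If $M$ is not simply connected, then one summand in any decomposition of $M$
as a contact connected sum is homeomorphic to~$S^{2n+1}$.
\end{thm}

Hofer's hypothesis is purely topological, whereas Theorem~\ref{thm:GZ}
requires knowledge of the contact structure near the sphere. One would like
to know whether the sphere alone forces a contractible orbit. We shall see
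that it does not. The reason is that the Weinstein conjecture fails for
manifolds with boundary.

To say what this means, let $(W,\lambda)$ be a Liouville domain. A
\emph{flow box} over $W$ is a product $([-L,L]\times W,\rmd t+\lambda)$.
We say that a compact manifold $P$ with contact form $\alpha$
{\bf has the boundary of a flow box} if a neighbourhood of $\partial P$ is
identified, by a diffeomorphism preserving the contact forms, with a
neighbourhood of the boundary in a flow box. Such a $P$ is a sutured
contact manifold in the sense of~\cite{cghh11}. If $P$ is not a product,
some Reeb orbit has to stay in $P$ for all time. By the \emph{sutured
Weinstein conjecture} we mean the assertion that an adapted Reeb flow on a
sutured manifold other than a product has a periodic orbit.

In dimension three this was proved by Eliashberg and Hofer~\cite{elho94}
when $W$ is a disc. Colin, Ghiggini and Honda~\cite{cgh} then characterised
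product sutured $3$-manifolds by the absence of periodic orbits. In higher
dimensions there are positive results when $W$ is a ball~\cite{geze16b} or
a stabilised cotangent bundle~\cite{bsz19,kwz}. Geiges, R\"ottgen and
Zehmisch~\cite{grz14} found Reeb flows on $\R^{2n+1}$, $n\geq 2$, that are
standard at infinity and have trapped orbits but no periodic ones. The
manifold in their example is still a product, and a deformation of the
contact form removes the trapped orbits. In the following theorem the
trapped orbits are forced by the topology.

\begin{thm}
\label{thm:neck}
For every $n\geq 3$ there is a compact, connected manifold $P$ of dimension
$2n+1$ with a contact form $\alpha$ such that
\begin{itemize}
\item[(i)] $(P,\alpha)$ has the boundary of a flow box over a Liouville
domain $W_+\sqcup W_-$ with two components, and
\item[(ii)] the Reeb flow of $\alpha$ has no periodic orbit.
\end{itemize}
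In particular, the sutured Weinstein conjecture is false in dimension $2n+1$.
\end{thm}

Thus $P$ is a neck that joins two flow boxes without creating a periodic
orbit. We insert it into a suitable circle bundle to obtain the next two
results.

\begin{thm}
\label{thm:connected}
For every $n\geq 4$ there is a closed, connected manifold $M$ of dimension
$2n+1$ with a hypertight contact form such that
\begin{itemize}
\item[(i)] $\pi_1(M)\cong G*\Z$ with $G$ an infinite group, and
\item[(ii)] $M$ is diffeomorphic to $M'\# E$, where $E$ is an
$S^n$-bundle over~$S^{n+1}$.
\end{itemize}
\end{thm}

\begin{thm}
\label{thm:sphere}
For $n\geq 14$, the manifold $M$ in Theorem~\ref{thm:connected} can be chosen
to contain a smoothly embedded non-separating $2n$-sphere. It then has
$S^1\times S^{2n}$ as a connected summand.
\end{thm}

So neither half of Theorem~\ref{thm:GZ} remains true without its
contact-geometric hypothesis.

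\begin{cor}
In every odd dimension $\geq 9$ there is a closed hypertight contact manifold
that is a smooth connected sum of two manifolds other than homotopy spheres,
but not a contact connected sum of two such manifolds.
\end{cor}

\begin{proof}
Take $M=M'\# E$ from Theorem~\ref{thm:connected}. The group $\pi_1(M')$ is
infinite, and $H_n(E)\neq 0$ by the construction in
Section~\ref{subsection:split}. Theorem~\ref{thm:GZ} rules out a contact
decomposition of this kind.
\end{proof}

The manifolds $M$ have many non-contractible periodic orbits, so our results
do not decide the Weinstein conjecture for closed manifolds.

\vspace{1mm}

The neck is built in Section~\ref{section:neck} from two independent units
in a totally real number field. They give a Reeb flow with a compact
invariant manifold $N$ of saddle type. This flow covers a linear flow on a
$2$-torus, whose slope is irrational because a real embedding of a field is
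injective. We glue this saddle to its mirror image, much as in Wilson's
plug~\cite{wils66}. The Liouville domains $W_{\pm}$ that appear are close
relatives of those found by Geiges~\cite{geig94} and by Massot,
Niederkr\"uger and Wendl~\cite{mnw13}; the use of units to construct such
domains is taken from~\cite{mnw13}.

The cross-section of the neck is not a sphere, but $N\times S^{n-2}$.
In Section~\ref{section:enlarge} we enlarge $W_{\pm}$ so as to kill enough
of the topology of~$N$, and we embed the result in a closed symplectically
aspherical manifold. The prequantisation bundle over that manifold is where
the neck is inserted.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The aperiodic neck}
\label{section:neck}
Throughout this section $n\geq 3$. The index $i$ runs from $1$ to~$n$, and
the index $j$ from $3$ to~$n$.

\subsection{Two units}
Choose a totally real number field of degree $n$, with real embeddings
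$\sigma_1,\ldots,\sigma_n$. They map the ring of integers onto a lattice
$\Lambda\subset\R^n$, and we set $T^n=\R^n/\Lambda$. By Dirichlet's unit
theorem, the vectors $(\log\sigma_i(\varepsilon))_i$, with $\varepsilon$ a
totally positive unit, form a lattice $U$ in the hyperplane
$\{a\in\R^n\co\sum a_i=0\}$. For $a\in U$ the diagonal matrices
$\rme^{\pm a}$ with entries $\rme^{\pm a_i}$ preserve~$\Lambda$.

Consider planes in this hyperplane of the form
\[ \Pi=\{a\in\R^n\co a_j=-b_ja_1-c_ja_2\;\text{for all $j$}\},
\;\;\; b_j,c_j>0.\]
They form an open subset of the Grassmannian of the hyperplane. It is
non-empty, since we can take $b_j=c_j=1/(n-2)$. The planes spanned by two
vectors of $U$ are dense, so we can fix $\Pi$ such that $\Gamma:=\Pi\cap U$
is a lattice in~$\Pi$. The injectivity of $\sigma_1$ gives
\begin{equation}
\label{eqn:irrational}
a_1\neq 0\;\;\text{for all}\;\; a\in\Gamma\setminus\{0\}.
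\end{equation}
A point $s\in\Pi$ is determined by its coordinates $s_1,s_2$. Set
\[ N=(\Pi\times T^n)/\Gamma,\;\;\; a\cdot(s,q)=(s+a,\rme^{-a}q).\]
This is a closed $(n+2)$-manifold with a $T^n$-bundle projection
$\pi\co N\rightarrow T^2:=\Pi/\Gamma$. We also write $T^2\subset N$ for the
section $\{q=0\}$.

\subsection{The Liouville domains}
\label{subsection:domains}
The group $\Gamma$ acts on
\[ \HH=\{(p,q)\in\R^n\times T^n\co p_1>0\}\;\;\;\text{by}\;\;\;
a\cdot(p,q)=(\rme^ap,\rme^{-a}q).\]
This action preserves the Liouville form $\lambda=\sum p_i\,\rmd q_i$, whose
Liouville vector field is $Y=\sum p_i\,\partial_{p_i}$.

On $\{p_2\neq 0\}$ write $\ell=\log|p_2|$. Define $s\in\Pi$ by
$(s_1,s_2)=(\log p_1,\ell)$, and set
\[ y_j=\rme^{-s_j}p_j=p_j\,p_1^{b_j}|p_2|^{c_j}.\]
The $y_j$ are $\Gamma$-invariant, and they extend continuously by zero over
$\{p_2=0\}$. The coordinates $(s,q,y)$ identify each of the manifolds
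$\hW_{\pm}:=\{\pm p_2>0\}/\Gamma$ with $N\times\R^{n-2}$. We have
\begin{equation}
\label{eqn:Yy}
Y(y_j)=(1+b_j+c_j)\,y_j,
\end{equation}
so $W_{\pm}:=\{|y|\leq 2\}\cong N\times D^{n-2}$ is a Liouville domain with
completion $\hW_{\pm}$. We regard $N$ as the submanifold $\{y=0\}$
of~$W_{\pm}$, and we write $W=W_+\sqcup W_-$ and $\hW=\hW_+\sqcup\hW_-$.

\subsection{The two saddles}
Equip $\R\times\HH$ with the contact form $\alpha=\rmd z+\lambda$ and its
Reeb vector field~$\partial_z$. For $\kappa\in\R$, the \emph{$\kappa$-action}
\[ a\cdot(z,p,q)=(z+\kappa a_2,\rme^ap,\rme^{-a}q)\]
of $\Gamma$ preserves~$\alpha$. The quotient of $\{p_2\neq 0\}$ by the
$0$-action is $\R\times\hW$; there we write $t$ in place of~$z$.

Let $\Sad$ be the quotient of all of $\R\times\HH$ by the $1$-action. This
time define $s\in\Pi$ by $(s_1,s_2)=(\log p_1,z)$, and introduce the
invariant functions
\[ u=p_2\,\rme^{-z},\;\;\; w_j=p_j\,p_1^{b_j}\rme^{c_jz}.\]
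The coordinates $(s,q,u,w)$ show that the action is free and proper, and that
\[ \Sad\cong N\times\R\times\R^{n-2}.\]
The Reeb flow on $\Sad$ is complete. It is given by
\[ \dot{s}_1=0,\;\;\;\dot{s}_2=1,\;\;\;\dot{q}=0,\;\;\;
\dot{u}=-u,\;\;\;\dot{w}_j=c_jw_j.\]
Likewise, let $\Sad'$ be the quotient by the $(-1)$-action. Here we write
$z'$ for the first coordinate, and we use $(s_1,s_2)=(\log p_1,-z')$ and
\[ u'=p_2\,\rme^{z'},\;\;\; w_j'=p_j\,p_1^{b_j}\rme^{-c_jz'}.\]
In these coordinates the Reeb flow on $\Sad'$ is that on $\Sad$ with the
time reversed.

\begin{lem}
\label{lem:aperiodic}
The Reeb flows on $\Sad$ and $\Sad'$ have no periodic orbits.
\end{lem}

\begin{proof}
Both flows project to a non-constant linear flow on $\Pi/\Gamma$ in the
direction of the line $\{s_1=0\}$. By~\eqref{eqn:irrational}, this line meets
$\Gamma$ in the origin only.
\end{proof}

\subsection{Gluing the saddles}
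For a smooth function $h=h(p)$ define
\[ \Phi_h(z,p,q)=\bigl(z+h-Y(h),\,p,\,q+\nabla h\bigr).\]
From $\rmd\bigl(Y(h)\bigr)=\rmd h+\sum p_i\,\rmd(\partial_ih)$ we get
$\Phi_h^*\alpha=\alpha$. Also, $\Phi_g\circ\Phi_h=\Phi_{g+h}$. Say that $h$
has \emph{weight} $\nu$ if $h(\rme^ap)=h(p)+\nu a_2$ for all $a\in\Gamma$.
Then $Y(h)$ is invariant and $\nabla h(\rme^ap)=\rme^{-a}\nabla h(p)$. Hence
$\Phi_h$ intertwines the $\kappa$-action with the $(\kappa+\nu)$-action.

The function $\ell$ has weight~$1$. So we obtain diffeomorphisms
\[ \iota=\Phi_{\ell}\co\R\times\hW\longrightarrow\Sad\setminus\{u=0\},
\;\;\;\;
\iota'=\Phi_{-\ell}\co\R\times\hW\longrightarrow\Sad'\setminus\{u'=0\}\]
that preserve the contact forms. On $\R\times\hW_{\pm}$ they satisfy
\begin{equation}
\label{eqn:u}
u\circ\iota=\pm\rme^{1-t},\;\;\;\; u'\circ\iota'=\pm\rme^{1+t}.
\end{equation}

On the set where $(p_3,\ldots,p_n)\neq 0$, define a smooth function
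$\zeta(p)$ by the equation
\[ \sum_j\theta_j=1,\;\;\;\text{where}\;\;
\theta_j:=\bigl(p_j\,p_1^{b_j}\rme^{c_j\zeta}\bigr)^2.\]
This function has weight~$1$, and
\[ Y(\zeta)=-\sum_j(1+b_j)\theta_j\Big/\sum_j c_j\theta_j\]
is bounded. On $\Sad$ and $\Sad'$, respectively, we have
\begin{equation}
\label{eqn:w}
|w|^2=\sum_j\theta_j\,\rme^{2c_j(z-\zeta)},\;\;\;\;
|w'|^2=\sum_j\theta_j\,\rme^{2c_j(-z'-\zeta)}.
\end{equation}
Where $p_2\neq 0$, the difference $\eta:=\zeta-\ell$ solves
$\sum y_j^2\rme^{2c_j\eta}=1$. So $\eta$ is a smooth function of $y\neq 0$,
and $\eta\geq 0$ for $|y|\leq 1$.

Let $\chi=\chi(|y|)$ be a smooth function with values in $[0,1]$, equal to
$1$ for $|y|\leq 1/2$ and to $0$ for $|y|\geq 1$. Set
\[ h=-2\zeta+2(1-\chi)\eta.\]
Since $\chi=1$ near $\{p_2=0\}$, this function is smooth wherever
$(p_3,\ldots,p_n)\neq 0$. It has weight~$-2$, so $\Phi_h$ induces a
diffeomorphism $\Sad\setminus\{w=0\}\rightarrow\Sad'\setminus\{w'=0\}$.
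We define
\[ \hP=\Sad\cup_{\Phi_h}\Sad'.\]

The function $(1-\chi)\eta$ is smooth on the closed disc $\{|y|\leq 1\}$.
By~\eqref{eqn:Yy}, both this function and its $Y$-derivative are bounded
there. As $Y(\zeta)$ is bounded, too, the gluing map satisfies
$z'=z-2\zeta+O(1)$, that is,
\begin{equation}
\label{eqn:z}
-z'-\zeta=-(z-\zeta)+O(1)\;\;\;\text{uniformly on}\;\;\{|y|\leq 1\}.
\end{equation}

\begin{lem}
\label{lem:Hausdorff}
The space $\hP$ is a connected Hausdorff manifold. It carries a contact form
$\alpha$ whose Reeb flow is complete and has no periodic orbit.
\end{lem}

\begin{proof}
For the Hausdorff property we show that the graph of $\Phi_h$ is closed in
$\Sad\times\Sad'$. Take a sequence in $\Sad\setminus\{w=0\}$ that converges
to a point of $\{w=0\}$. Along this sequence $y_j=w_j|u|^{c_j}$ tends to
zero, and $z-\zeta\rightarrow-\infty$ by~\eqref{eqn:w}. Then \eqref{eqn:z}
and \eqref{eqn:w} give $|w'|\rightarrow\infty$, so the image sequence has no
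limit in~$\Sad'$.

The gluing map preserves $\alpha$, and its domain is a union of Reeb orbits.
So $\Sad$ and $\Sad'$ are flow-invariant open subsets of~$\hP$, and
Lemma~\ref{lem:aperiodic} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:neck}}
It remains to identify the ends of~$\hP$. On $\{y\neq 0\}$, the transition
map between the charts $\iota$ and $\iota'$ is
\[ (\iota')^{-1}\circ\Phi_h\circ\iota=\Phi_{h+2\ell}=\Phi_{-2\chi\eta}.\]
It preserves $y$, it is the identity for $|y|\geq 1$, and it sends $t$ to
\[ t'=t-2\chi\eta+2\,Y(\chi\eta).\]
Here $\chi\eta\geq 0$, and $Y(\chi\eta)=\chi\cdot(Y(\zeta)-1)+\eta\,Y(\chi)$
is bounded. Hence there is an $L_0>0$ with $t'\leq t+2L_0$ everywhere.

Set $K=[-L_0,L_0]\times\{|y|\leq 1\}$, and define
$e\co(\R\times\hW)\setminus K\rightarrow\hP$ by
\[ e=\iota\;\;\text{on}\;\;\{t<-L_0\}\cup\{|y|>1\},\;\;\;\;
e=\iota'\;\;\text{on}\;\;\{t>L_0\}\cup\{|y|>1\}.\]
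This is a well-defined local diffeomorphism with $e^*\alpha=\rmd t+\lambda$.
It is injective, because $t<-L_0$ implies $t'<L_0$, and because $\iota$ and
$\iota'$ map $\{y=0\}$ to disjoint subsets of~$\hP$.

We claim that the complement of the image of $e$ is compact. Let $x$ be a
point of this closed set. Then $|y|\leq 1$ at~$x$. By~\eqref{eqn:u} we have
$|u|\leq\rme^{1+L_0}$ if $x\in\Sad$, and $|u'|\leq\rme^{1+L_0}$ if
$x\in\Sad'$. If $x\notin\Sad$, then $x\in\Sad'$ and $w'=0$. If $x\in\Sad$
and $|w|>1$, then $z>\zeta$, so \eqref{eqn:z} and \eqref{eqn:w} give a
uniform bound on~$|w'|$. In the remaining case $x\in\Sad$ and $|w|\leq 1$.
Thus $x$ lies in a fixed compact subset of $\Sad$ or of~$\Sad'$, as claimed.

Now set $L=L_0+1$, and let $P\subset\hP$ be the complement of the image under
$e$ of $(\R\times\hW)\setminus([-L,L]\times W)$. Then $P$ is compact and has
the boundary of the flow box $[-L,L]\times W$. It is a deformation retract
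of~$\hP$, and hence connected. By Lemma~\ref{lem:Hausdorff} it contains no
periodic orbit. This proves Theorem~\ref{thm:neck}.

\vspace{1mm}

We record two properties of $P$ for later use.

\begin{lem}
\label{lem:P}
\begin{itemize}
\item[(i)] The manifold $P$ contains a cylinder $T^n\times[-1,1]$ that meets
$\partial P$ only in its two ends, and there transversely. These ends are
fibres of the two copies of $N$ in $\{-L\}\times W_{\pm}$.
\item[(ii)] For $n\geq 4$, the inclusion of $\{-L\}\times W_+$ in $P$ is
surjective on fundamental groups.
\end{itemize}
\end{lem}

\begin{proof}
The map $\iota$ sends $\{-L\}\times N\subset\R\times\hW_{\pm}$ onto
$N\times\{\pm\rme^{1+L}\}\times\{0\}\subset\Sad$ by a fibre-preserving
diffeomorphism. For (i), take
$T^n\times[-\rme^{1+L},\rme^{1+L}]\times\{0\}\subset\Sad$. It also follows
that $\{-L\}\times W_+\rightarrow\Sad$ is a homotopy equivalence. The
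complement of $\Sad$ in $\hP$ is the submanifold $\{w'=0\}$ of
codimension~$n-2$, which gives~(ii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Enlarging the Liouville domains}
\label{section:enlarge}
The aim of this section is to prove the following two propositions. When we
say that a Liouville domain contains another one, we mean that the smaller
one lies in the interior and that the Liouville forms agree on it.

\begin{prop}
\label{prop:B}
For $n\geq 4$, the domain $W_{\pm}$ is contained in a simply connected
Liouville domain $B_{\pm}$ with connected boundary, in which the fibre
$T^n\subset N$ and the section $T^2\subset N$ are null-homotopic. For
$n\geq 14$ one can choose $B_{\pm}$ to be contractible.
\end{prop}

\begin{prop}
\label{prop:X}
Let $(B,\lambda)$ be a Liouville domain of dimension $2n\geq 6$ with
connected boundary. There is a closed, connected symplectic $2n$-manifold
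$(X,\omega)$ such that $[\omega]$ is integral and vanishes on $\pi_2(X)$, and
such that $(B,\epsilon\,\rmd\lambda)$ embeds symplectically in $X$ for all
small $\epsilon>0$.
\end{prop}

\subsection{A Liouville handle}
Since $\dim N>n$, Weinstein handles do not suffice for
Proposition~\ref{prop:B}. We use a handle whose core is itself a Liouville
cobordism; for related cobordisms built along contact submanifolds of
codimension two, see~\cite{zhou}. The construction rests on three
$h$-principles.
\begin{itemize}
\item[(H1)] Every almost contact structure on a closed manifold of dimension
$\geq 3$ is homotopic to an overtwisted contact structure~\cite{bem15}.
\item[(H2)] Every formal isocontact embedding of a closed contact manifold,
with codimension two, in a contact manifold of dimension $\geq 5$ is
isotopic to an isocontact embedding~\cite[Theorem~2]{cpp21}.
\item[(H3)] A connected almost symplectic cobordism of dimension $\geq 6$
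from a non-empty overtwisted contact manifold to a non-empty contact manifold
admits the structure of a Liouville cobordism between them~\cite{elmu23}.
\end{itemize}

\begin{lem}
\label{lem:cone}
Let $V$ be a Liouville domain of dimension $2n\geq 8$. Let $F\subset V$ be a
compact, connected, neatly embedded submanifold of codimension two, with
trivial normal bundle and non-empty connected boundary. Suppose that there
are
\begin{itemize}
\item[(i)] an almost complex structure $J$ on~$V$, homotopic to a compatible
one, for which $F$ is an almost complex submanifold, and
\item[(ii)] an embedding $F\subset\C^{n-1}$ under which $J|_F$ is homotopic
to~$\rmi$.
\end{itemize}
Then $V$ is contained in a Liouville domain $B$ such that the inclusion is
homotopy equivalent to the quotient map $V\rightarrow V/F$.
\end{lem}

\begin{proof}
The complex tangencies of $J$ make $C:=\partial F$ an almost contact
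submanifold of~$\partial V$, for an almost contact structure on $\partial V$
homotopic to the given contact structure. By (H1) there is an overtwisted
contact structure on $C$ in the induced homotopy class. The inclusion
$C\subset\partial V$ then underlies a formal isocontact embedding. By (H2) we
may assume, after an isotopy, that it is isocontact.

Let $D^{2n-2}\subset\C^{n-1}$ be a large ball, and set
$Z=D^{2n-2}\setminus\Int(F)$. By (ii), this is a connected almost complex
cobordism from $C$ to the standard contact sphere. So (H3) gives a Liouville
form $\lambda_Z$ on~$Z$ with concave boundary~$C$.

The conformal symplectic normal bundle of $C$ has rank two, so it is trivial.
Write $\mu$ for the radial Liouville form on~$\C$. We apply the contact
neighbourhood theorem~\cite[Section~2.5]{geig08}, push $\partial V$ outwards
in the completion, and multiply $\lambda_Z$ by a large constant. In this way
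the contact form on a neighbourhood $C\times D^2_{2\delta}$ of $C$ in
$\partial V$ becomes $\lambda_Z|_{TC}+\mu$.

The Liouville vector field of $(Z\times D^2_{\delta},\lambda_Z+\mu)$ points
inwards along $C\times D^2_{\delta}$, and outwards along the other two faces.
Use the Liouville flows to glue $Z\times D^2_{\delta}$ to $V$ along
$C\times D^2_{\delta}$. The Liouville vector field of the union points
outwards along all faces, so rounding the corners yields a Liouville
domain~$B$. Finally,
\[ B\simeq V\cup_CZ=V\cup_FD^{2n-2}\simeq V/F.\qedhere\]
\end{proof}

\subsection{Untwisted embeddings}
We want to apply Lemma~\ref{lem:cone} to the submanifolds
\[ F_0=\pi^{-1}(0)\times D^{n-2}\cong T^n\times D^{n-2},\;\;\;\;
F_1=\{y_{n-1}=y_n=0\}\cong N\times D^{n-4}\]
of $W_{\pm}=N\times D^{n-2}$. The invariant coframe
$(\rme^{-s_i}\rmd p_i,\rme^{s_i}\rmd q_i)$ puts $\rmd\lambda$ into standard
form. Along $N$ it agrees, up to order and the sign of $\rmd s_2$, with the
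product coframe $(\vartheta,\rmd y)$, where
\[ \vartheta=(\rmd s_1,\rmd s_2,\rme^{s_1}\rmd q_1,\ldots,\rme^{s_n}\rmd q_n)
\co TN\longrightarrow\R^{n+2}.\]
Hence any almost complex structure that has constant coefficients in the
product coframe and induces the symplectic orientation is homotopic to a
compatible one.

The tangent bundles of $F_0$ and $F_1$ are each cut out by two members of the
product coframe. So condition (i) of Lemma~\ref{lem:cone} holds for a suitable
constant~$J$, and $F_0,F_1$ inherit parallelisations. Call a codimension zero
embedding of parallelised $k$-manifolds {\bf untwisted} if its differential,
regarded as a map to $\GL_k(\R)$, is null-homotopic. An untwisted embedding
of $F_0$ or $F_1$ in $\R^{2n-2}$, followed by a suitable linear isomorphism
with $\C^{n-1}$, satisfies condition~(ii).

\begin{lem}
\label{lem:F0}
For $n\geq 4$, the manifold $F_0$ has an untwisted embedding in $\R^{2n-2}$.
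\end{lem}

\begin{proof}
The differential of an embedding $S^1\times D^2\rightarrow D^1\times D^2$
defines a class in $\pi_1(\GL_3(\R))=\Z_2$. A full twist of the solid torus
changes this class, so there is an untwisted embedding. Applying it to the
circle factors one after the other, we obtain an untwisted embedding
$T^n\times D^2\rightarrow(D^1)^n\times D^2$. Now take the product
with~$D^{n-4}$.
\end{proof}

For $F_1$ we use two classical results about a closed $d$-manifold~$N$, valid
for $2m\geq 3(d+1)$. Write $\Delta\subset N\times N$ for the diagonal. A map
on a symmetric subset of $N\times N$, or on the tangent sphere bundle, is
called \emph{odd} if it changes sign when the factors are exchanged, or under
the antipodal map, respectively.
\begin{itemize}
\item[(E1)] Every odd map $(N\times N)\setminus\Delta\rightarrow S^{m-1}$ is
homotopic, through odd maps, to the normalisation of
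$(x,x')\mapsto f(x)-f(x')$ for some smooth embedding
$f\co N\rightarrow\R^m$; see~\cite{haef62}.
\item[(E2)] Two bundle monomorphisms $TN\rightarrow\R^m$ are homotopic if the
induced maps from the tangent sphere bundle to $S^{m-1}$ are homotopic
through odd maps; see~\cite{hahi62}.
\end{itemize}

\begin{lem}
\label{lem:F1}
For $n\geq 14$, the manifold $F_1$ has an untwisted embedding in $\R^{2n-2}$.
\end{lem}

\begin{proof}
With $d=n+2$ and $m=2n-2$ we have $2m\geq 3(d+1)$ and $m\geq n+12$. We are
going to construct a continuous odd map
\[ \Psi=(\Psi_1,\Psi_2,\Psi_3)\co N\times N\longrightarrow
\R^3\times\R^{n+3}\times\C^3\subset\R^m\]
that vanishes exactly on~$\Delta$.

\vspace{1mm}

(1) Embed $T^2$ in $\R^3$ and set $\Psi_1(x,x')=\pi(x)-\pi(x')$.

\vspace{1mm}

(2) The involution $[s,q]\mapsto[s,-q]$ of $N$ is free outside the set
$N_0=\{2q=0\}$. Since $\dim N=n+2$, obstruction theory gives a map
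$N\setminus N_0\rightarrow S^{n+2}$ that changes sign under this involution.
Multiply it by an invariant distance from~$N_0$. The result is a continuous
map $g\co N\rightarrow\R^{n+3}$ with zero set~$N_0$. If $\pi(x)$ is close to
$\pi(x')$, write $x=[s,q]$ and $x'=[s',q']$ with $s$ close to~$s'$, and set
\[ \Psi_2(x,x')=\beta(|s-s'|)\cdot g\bigl([(s+s')/2,\,q-q']\bigr).\]
Here $\beta$ is a cut-off function with small support, equal to $1$ near~$0$.
Extend $\Psi_2$ by zero. This map is well defined and odd.

\vspace{1mm}

(3) The common zero set of $\Psi_1$ and $\Psi_2$ is $\Delta\sqcup\Delta'$,
where $\Delta'$ is the compact set of pairs in the same fibre whose
difference has order two. For each $\tau\in T^n$ of order two, choose a
character $\psi_{\tau}\co T^n\rightarrow S^1\subset\C$ with
$\psi_{\tau}(\tau)=-1$. Cover $T^2$ by three open sets, each a disjoint union
of discs. Choose a subordinate partition of unity $\rho_1,\rho_2,\rho_3$, and
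trivialise $N$ over each of the three sets by lifting it to~$\Pi$.
On~$\Delta'$, define the $k$th component of $\Psi_3(x,x')$ as
\[ \rho_k(\pi(x))\cdot\psi_{q-q'}(q),\]
where $q,q'$ are the fibre coordinates of $x,x'$ in the $k$th trivialisation.
This map is odd and nowhere zero on~$\Delta'$. Extend it continuously to
$N\times N$, by zero near~$\Delta$, and take the odd part of the extension.

\vspace{1mm}

The coordinates $(s,q)$ give $N$ an affine structure. Identify the tangent
sphere bundle with the set of pairs $(x+v,x-v)$, where $|\vartheta(v)|$
equals a small constant. On this set $\Psi$ does not depend on the fibre
coordinate of~$x$. So it factors through the equivariant map
\[ (x,v)\longmapsto\bigl(\pi(x),\vartheta(v)/|\vartheta(v)|\bigr)
\in T^2\times S^{n+1}.\]
The same holds for the map induced by
$\vartheta\co TN\rightarrow\R^{n+2}\subset\R^m$. Any two odd maps
$T^2\times S^{n+1}\rightarrow S^{m-1}$ are homotopic through odd maps,
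because $n+3<m-1$.

Now apply (E1) to $\Psi/|\Psi|$. By (E2) and the preceding paragraph, the
differential of the resulting embedding $f\co N\rightarrow\R^m$ is homotopic
to $\vartheta$ through bundle monomorphisms. Transport the constant normal
framing of $\vartheta$ along this homotopy. The tubular neighbourhood map
$N\times D^{n-4}\rightarrow\R^m$ of $f$ with this framing is untwisted.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:B}}
For $n\geq 14$, Lemmas \ref{lem:cone} and~\ref{lem:F1} give a Liouville
domain $B_{\pm}\simeq W_{\pm}/F_1$. It is contractible, and hence has
connected boundary.

For any $n\geq 4$, Lemmas \ref{lem:cone} and~\ref{lem:F0} give a Liouville
domain $B_0\simeq N/T^n$ containing~$W_{\pm}$. Its boundary is connected,
since $H_1(B_0,\partial B_0)\cong H^{2n-1}(B_0)=0$. The group $\pi_1(B_0)$ is
generated by loops in $\partial W_{\pm}$. These can be moved off the
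attaching locus of the handle, which has codimension two, so
$\pi_1(\partial B_0)\rightarrow\pi_1(B_0)$ is onto. Attach Weinstein
$2$-handles along generators of $\pi_1(\partial B_0)$, cf.\
\cite[Chapter~6]{geig08}. The new domain $B_1$ and its boundary are simply
connected.

Consider the image of the class $[T^2]\in H_2(B_1)$ in
\[ H_2(B_1,\partial B_1)\cong H^{2n-2}(B_1)\cong H^{2n-2}(N).\]
It vanishes, because $T^2$ can be pushed off $N$ in the $y$-direction. So
$[T^2]$ is represented by a $2$-sphere in~$\partial B_1$. By the
$h$-principle for subcritical isotropic embeddings, this sphere can be taken
to be embedded and isotropic. Its conformal symplectic normal bundle is
trivial, since $c_1(W_{\pm})=0$. Attach a Weinstein $3$-handle along it, and
call the result~$B_{\pm}$. Now $T^2$ is null-homologous in the simply
connected space~$B_{\pm}$, and therefore null-homotopic. The fibre $T^n$ is
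null-homotopic already in~$B_0$.

\subsection{Proof of Proposition~\ref{prop:X}}
We adapt the method by which Lisca and Mati\'c~\cite{lima97} embed Stein
domains in projective manifolds, and arrange for the projective manifold to
lie in an abelian variety. Thanks to the Liouville flow, it suffices to find
an embedding for one value of~$\epsilon$.

\vspace{1mm}

(1) Every closed contact manifold of dimension $\geq 5$ has a Weinstein
cobordism to a Stein fillable one~\cite{coet20,laza20}. After attaching such
a cobordism to~$B$, we may assume that $\partial B$ has a Stein filling.
Embed the interior $\hV$ of this filling as a closed complex submanifold
of some~$\C^k$, and write $\mu$ for the radial Liouville form on a complex
vector space. Two exhausting strictly plurisubharmonic functions with
complete Liouville flows define exact symplectomorphic structures
\cite{elgr91}, \cite[Chapter~11]{ciel12}. So $(\hV,\mu)$ is exact
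symplectomorphic to the completion of the filling. Hence there is a Liouville
domain $(V,\lambda_V)$ in $\hV$ such that $\lambda_V-\mu$ is exact, and such
that $\partial V$ and $\partial B$ can be identified by a diffeomorphism
preserving the contact forms.

By Moser's argument, the existence of such a copy of $(V,\lambda_V)$
persists when the form $\mu|_{\hV}$ undergoes a $C^{\infty}$-small
perturbation near~$V$. We use this in the next two steps.

\vspace{1mm}

(2) Let $\Omega\supset V$ be the intersection of $\hV$ with a large open
ball. This is a relatively compact Runge open set in~$\hV$. By
\cite[Theorem~1.8]{dls94}, it is biholomorphic to a Runge open set in
$X_1\setminus H$, where $X_1$ is a projective manifold and $H$ an ample
divisor. Approximate the $k$ coordinate functions near $V$ by regular
functions $f_1,\ldots,f_k$ on $X_1\setminus H$. For large $l$ these have
poles bounded by~$lH$, and $lH$ is very ample. Let $f_{k+1},\ldots,f_r$ be
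small multiples of a basis of the space of functions with poles bounded
by~$lH$. Then $[1:f_1:\ldots:f_r]$ embeds $X_1$ in $\CP^r$, and
$X_1\cap\C^r$ contains a copy of $V$ on which $\lambda_V-\mu$ is exact.

\vspace{1mm}

(3) Let $A$ be an abelian variety of dimension~$r$, with an integral K\"ahler
form $\omega_A$ and a finite morphism $\varpi\co A\rightarrow\CP^r$. After
composing $\varpi$ with a projective transformation, we may assume that it
identifies an open set $O\subset A$ with a ball about $0\in\C^r$, and that
$\omega_A=\rmd\mu$ at the centre. On $O$ the form $\omega_A$ has a primitive
$\mu_A$ that differs from $\mu$ by terms of second order. Write $m_{\delta}$
for multiplication by~$\delta>0$. Then $\delta^{-2}m_{\delta}^*\mu_A$
converges to $\mu$ in $C^{\infty}_{\mathrm{loc}}$ as $\delta\rightarrow 0$.

Fix a small~$\delta$. By Sard's theorem, there is a projective transformation
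$\gamma$ arbitrarily close to $m_{\delta}$ such that $\varpi$ is transverse
to $\gamma(X_1)$. Then $X_0:=\varpi^{-1}(\gamma(X_1))$ is a closed complex
submanifold of~$A$. The set $X_0\cap O$ contains a copy of $V$ on which
$\delta^2\lambda_V-\mu_A$ is exact.

\vspace{1mm}

(4) Choose a smaller ball $O'\subset O$ that still contains~$V$. Cutting off
$\mu_A$ outside~$O'$, we can write $\omega_A=\omega'+\rmd\mu'$, where
$\omega'=0$ and $\mu'=\mu_A$ on~$O'$. On $X_0$ we add an exact form to $\mu'$
so that $\mu'=\delta^2\lambda_V$ on~$V$. Now cut out $V$ and glue in $B$ by
means of the Liouville flows:
\[ X=\bigl(X_0\setminus\Int(V)\bigr)\cup B.\]
The form $\mu'$ extends over $B$ as $\delta^2\lambda$. The inclusion of
$X_0\setminus\Int(V)$ in $A$ extends to a smooth map
$\phi\co X\rightarrow A$ with $\phi(B)\subset O'$. Then
$\omega:=\phi^*\omega'+\rmd\mu'$ is a symplectic form on~$X$, equal to
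$\delta^2\rmd\lambda$ on~$B$. Its class is $\phi^*[\omega_A]$. This class is
integral, and it vanishes on $\pi_2(X)$ because $\pi_2(A)=0$. Finally,
replace $X$ by its component containing~$B$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm:connected}}
\subsection{Inserting the neck}
Let $n\geq 4$. Join the domains $B_+$ and $B_-$ from
Proposition~\ref{prop:B} by a Weinstein $1$-handle. The result is a simply
connected Liouville domain $(B,\lambda)$ with connected boundary. Let
$(X,\omega)$ be as in Proposition~\ref{prop:X}, and fix an embedding of
$(B,\epsilon\,\rmd\lambda)$ with $1/\epsilon>2L+2$.

Let $M_0\rightarrow X$ be a principal $\R/\Z$-bundle with a connection form
$\alpha_0$ of curvature~$\omega$. This is a contact form whose Reeb orbits
are the fibres. Since $[\omega]$ vanishes on $\pi_2(X)$, the fibre has
infinite order in $G:=\pi_1(M_0)$.

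Over the simply connected domain~$B$, the connection
$\alpha_0-\epsilon\lambda$ is flat, and hence trivial. So the part of
$(M_0,\alpha_0/\epsilon)$ over $B$ is
\[ \bigl((\R/\epsilon^{-1}\Z)\times B,\,\rmd t+\lambda\bigr).\]
With $I=[-L-1,L+1]$, it contains the flow boxes
\[ [-L,L]\times W_{\pm}\;\subset\; D_{\pm}:=I\times B_{\pm}
\;\subset\; D:=I\times B.\]
The boundaries of $D_{\pm}$ and $D$ are the doubles of $B_{\pm}$ and~$B$, so
they are connected and simply connected.

Define $M$ by replacing $[-L,L]\times W\subset M_0$ with the neck $P$ from
Theorem~\ref{thm:neck}. The contact forms fit together to give a contact form
$\alpha$ on~$M$. We write $P_B\subset M$ for the part that replaces~$D$, and
$Q\subset M$ for the part that replaces $D_+\sqcup D_-$.

\begin{lem}
The contact form $\alpha$ on $M$ is hypertight.
\end{lem}

\begin{proof}
Both $D$ and $\partial D=\partial P_B$ are simply connected, so
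$\pi_1(M)=G*\pi_1(P_B)$. The projection onto $G$ is obtained by replacing
each passage of a loop through $P_B$ with an arbitrary path in $D$ that has
the same endpoints. We show that every periodic orbit has non-trivial image
in~$G$.

A periodic orbit that does not meet $P_B$ is a positive multiple of a fibre.
Consider one that does meet~$P_B$. The Reeb vector field equals $\partial_t$
on $P_B\setminus P$, and $P$ contains no periodic orbit. So the orbit is not
contained in~$P_B$, and it passes through $P_B$ a finite number $k\geq 1$ of
times. Each time it enters through $\{-L-1\}\times B$ and leaves through
$\{L+1\}\times B$. In between it follows the fibres. After the replacement
we have a loop in $(\R/\epsilon^{-1}\Z)\times B$ that winds $k$ times around
the first factor. As $B$ is simply connected, this loop is homotopic to the
$k$-fold fibre.
\end{proof}

\subsection{The fundamental group}
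Write $Q=Q_+\cup P\cup Q_-$, where
\[ Q_{\pm}=D_{\pm}\setminus\Int\bigl([-L,L]\times W_{\pm}\bigr).\]
The space $Q_{\pm}$ is the complement in $D_{\pm}$ of a tubular neighbourhood
of~$N$, which has codimension $n-1\geq 3$. So $Q_{\pm}$ is simply connected.
It meets $P$ in the connected manifold
\[ \partial\bigl([-L,L]\times W_{\pm}\bigr)=N\times S^{n-2}.\]
By van Kampen's theorem and Lemma~\ref{lem:P}~(ii), the manifold $Q$ is
connected and simply connected.

The complement $M_0\setminus\Int(D_+\sqcup D_-)$ is connected and has
fundamental group~$G$. It is glued to $Q$ along the two simply connected
hypersurfaces $\partial D_{\pm}$. Hence $\pi_1(M)\cong G*\Z$, which is
part~(i) of the theorem. Notice also that $\partial D_+$ does not
separate~$M$.

\subsection{A pair of dual spheres}
\begin{lem}
\label{lem:dual}
There are classes $a\in\pi_n(Q)$ and $b\in\pi_{n+1}(Q)$ with intersection
number~$\pm 1$, such that $TQ$ is trivial over~$a$.
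\end{lem}

\begin{proof}
We use that the suspension of a torus is homotopy equivalent to a wedge of
spheres, so that all its homology classes of positive degree are spherical.

Consider the $n$-cycle $T^2\times S^{n-2}\subset N\times S^{n-2}=Q_+\cap P$.
Let $*\in S^{n-2}$ be the point $t=-L$, $y=0$. By Proposition~\ref{prop:B},
the torus $T^2\times\{*\}$ is null-homotopic in
$\{-L\}\times B_+\subset Q_+$. So the inclusion of the cycle extends to a map
\[ (T^2\times S^{n-2})\cup\mathrm{Cone}(T^2\times\{*\})
\longrightarrow Q_+.\]
The domain is homotopy equivalent to $S^{n-2}\vee\Sigma^{n-2}T^2$. Thus the
cycle is homologous to a sphere $a$ that factors through this map. As a map
into $D_+$, the latter extends over the contractible space
$(T^2\times D^{n-1})\cup\mathrm{Cone}(T^2\times\{*\})$. Since $TQ$ and $TD_+$
agree over~$Q_+$, the bundle $TQ$ is trivial over~$a$.

Next take the cylinder from Lemma~\ref{lem:P}~(i). Prolong both its ends in
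the direction of $-\partial_t$ to the level $t=-L-1/2$. By
Proposition~\ref{prop:B}, they can be coned off in
$\{-L-1/2\}\times B_{\pm}$. This gives a map $\Sigma T^n\rightarrow Q$, whose
fundamental cycle is homologous to a sphere~$b$. That cycle meets
$N\times S^{n-2}$ transversely in a single fibre $T^n\times\{*\}$. So it
meets $T^2\times S^{n-2}$ transversely in a single point.
\end{proof}

\subsection{Splitting off the sphere bundle}
\label{subsection:split}
Represent $a$ by an embedded sphere $S^n\subset\Int(Q)$. Its normal bundle is
stably trivial and of rank $n+1$, hence trivial. By the relative Hurewicz
theorem, $\pi_{n+1}(Q,Q\setminus S^n)\cong\Z$ is generated by a normal disc.
Lemma~\ref{lem:dual} says that $b$ maps to a generator of this group. It
follows that the meridian of $S^n$ is null-homotopic in $Q\setminus S^n$.

Let $Q'$ be the result of a surgery along~$S^n$. This manifold is simply
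connected. The belt sphere of the surgery is isotopic to the meridian, so it
is null-homotopic in~$Q'$. For $n\geq 2$, homotopic embeddings of $S^n$ in a
simply connected $(2n+1)$-manifold are isotopic~\cite{haef61}. So the belt
sphere is an unknotted sphere inside a ball. We recover $Q$ from $Q'$ by a
surgery along this unknot, with some framing. Hence $Q\cong Q'\# E$, where
$E$ is an $S^n$-bundle over~$S^{n+1}$. The fibre of $E$ represents~$a$, so
$H_n(E)\neq 0$. Consequently $M\cong M'\# E$.

This completes the proof of Theorem~\ref{thm:connected}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem~\ref{thm:sphere}}
Let $n\geq 14$, and carry out the construction of $M$ with contractible
domains~$B_{\pm}$. After rounding its corners, $D_+=I\times B_+$ is a compact
contractible manifold with simply connected boundary. The $h$-cobordism
theorem shows that it is diffeomorphic to a ball. So $\partial D_+\subset M$
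is a smoothly embedded $2n$-sphere, and we have seen that it does not
separate. A regular neighbourhood of the union of this sphere and a circle
that crosses it once is a punctured $S^1\times S^{2n}$. This proves
Theorem~\ref{thm:sphere}.

\begin{rem}
(1) For $n\geq 14$, the manifold $P_B$ has the boundary of a flow box over a
\emph{contractible} Liouville domain, so $\partial P_B$ is a sphere. It has
no periodic Reeb orbit, and yet it is not simply connected. Thus the
characterisation of balls in~\cite{elho94,geze16b} depends on the symplectic
geometry of the cross-section, and not only on its topology.

(2) Our construction needs two independent units, and hence $n\geq 3$. We do
not know whether the sutured Weinstein conjecture holds in dimension five.
The bound $n\geq 14$ in Theorem~\ref{thm:sphere} comes from
Lemma~\ref{lem:F1} alone, and we do not expect it to be optimal.
\end{rem}

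\end{document}
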